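\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\br}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\GalQ}{\mathrm{Gal}_{\QQ}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
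\newtheorem{rmk}[equation]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{subsection}

\title{Shimura curves, Galois conjugation, and the $K(2)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Behrens identified his spectrum $Q(\ell)_{K(2)}$ with the homotopy fixed points of Morava $E$-theory under a group of quasi-isogenies, and proposed it as one half of the $K(2)$-local sphere. We recover the whole sphere, as an $E_\infty$-ring, by gluing two copies of $Q(\ell)_{K(2)}$ along a spectrum attached to the Shimura curve of discriminant $p\ell$. The gluing maps come from uniformizing this curve at two places of $\br{\QQ}$ above $\ell$. The result holds for every $p \ge 5$ and every prime $\ell$ generating $\ZZ_p^\times$, and also for $p\ell = 6$. At $p=2$ the sphere is replaced by a quadratic Galois extension. For $p \ge 5$ we determine exactly which pairs of places work, and show that each such pair supplies a connecting map for Behrens' duality sequence.
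\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $C$ be a supersingular elliptic curve over $\br{\FF}_p$ with a model over $\FF_p$. Its endomorphism ring $\calO$ is a maximal order in the quaternion algebra $D$ ramified at $p$ and $\infty$. Let $\pi \in \calO$ be the Frobenius endomorphism, and let $E_2$ be the Morava $E$-theory of the formal group of $C$ over $\br{\FF}_p$. The Galois group acts on $\calO$ through conjugation by $\pi$. Hence the extended Morava stabilizer group is
$$ \GG_2 = \calO_p^\times \rtimes \pi^{\widehat{\ZZ}}, $$
the profinite completion of $D_p^\times$. One has $S_{K(2)} \simeq E_2^{h\GG_2}$ \cite{DH}.

Let $\ell$ be a prime which topologically generates $\ZZ_p^\times$, or $\ZZ_2^\times/\{\pm 1\}$ if $p = 2$, and put
$$ \Gamma = \calO[1/p\ell]^\times \subset \GG_2. $$
This is the group called $\Gamma_{Gal}$ in \cite{Buildings}. Its closure $\td{\GG}_2$ is all of $\GG_2$ for odd $p$, and has index two for $p = 2$ \cite{BL}. Write $\td{S} = E_2^{h\td{\GG}_2}$, so that $\td{S} = S_{K(2)}$ for odd $p$.

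In \cite{Modular}, Behrens assembled an $E_\infty$-ring $Q(\ell)$ from $\mathit{TMF}$, $\mathit{TMF}_0(\ell)$, and isogenies of elliptic curves. Using the action of $\Gamma$ on a building, he then proved the following.

\begin{thm}[Behrens {\cite[Theorem~6.2.1]{Buildings}}]\label{thm:Behrens}
There is an equivalence $Q(\ell)_{K(2)} \simeq E_2^{h\Gamma}$, where $\Gamma$ is regarded as a discrete group.
\end{thm}

This spectrum is only a part of the sphere. Behrens conjectured that the unit $\eta$ and its $K(2)$-local dual form a cofiber sequence
\begin{equation}\label{eq:conj}
D_{K(2)}Q(\ell) \xrightarrow{D\eta} S_{K(2)} \xrightarrow{\eta} Q(\ell)_{K(2)}
\end{equation}
for odd $p$. He proved this for $(p,\ell) = (3,2)$ in \cite{Modular}, where it reinterprets the resolution of Goerss, Henn, Mahowald, and Rezk \cite{GHMR}.

Even when (\ref{eq:conj}) is known to be a cofiber sequence, it does not say how to put the sphere together. It does not specify the connecting map, and it does not see the ring structure. The absence of a natural connecting map is raised as a problem in both \cite{Modular} and \cite[\S 1.6]{Buildings}. In this paper we give a gluing construction which supplies both the connecting map and the ring structure.

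\subsection{Gluing two copies of $Q(\ell)$}

Let $B$ be the indefinite quaternion algebra ramified at $p$ and $\ell$, with maximal order $\calO_B$. Since $B_p \cong D_p$, the group
$$ \Delta = \{ x \in \calO_B[1/p\ell]^\times : \text{$x$ has positive reduced norm} \} $$
is a second arithmetic subgroup of $\GG_2$. Modulo its center, it uniformizes a Shimura curve over $\mathbb{C}$. The theorem of \v{C}erednik and Drinfeld says that $\Gamma$ uniformizes the same curve over $\QQ_\ell$.

Comparing the two uniformizations requires an embedding $\lambda : \br{\QQ} \to \br{\QQ}_\ell$. We show that each embedding determines maps of $E_\infty$-rings
$$ \td{S} \to Q_\lambda \to E_2^{h\Delta}, \qquad Q_\lambda \simeq Q(\ell)_{K(2)}. $$
Write $\GalQ = \mathrm{Gal}(\br{\QQ}/\QQ)$. Our main result is the following.

\begin{thm*}[Theorem~\ref{thm:main}]
Suppose that $p \ge 5$ or $p\ell = 6$, and fix $\lambda$. For all $\sigma$ in a nonempty open subset of $\GalQ$, the square
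\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
\td{S} \ar[r] \ar[d] & Q_{\lambda'} \ar[d] \\
Q_\lambda \ar[r] & E_2^{h\Delta}
}}
\qquad\qquad \lambda' = \lambda\sigma^{-1},
\end{equation}
is a pullback of $E_\infty$-rings.
\end{thm*}

For odd $p$ in this range, Theorem~\ref{thm:Behrens} thus extends to a formula for the sphere itself:
$$ S_{K(2)} \simeq E_2^{h\Gamma} \times_{E_2^{h\Delta}} E_2^{h\Gamma}. $$

One may picture (\ref{eq:square}) as a Heegaard splitting. Modulo its center, $\GG_2$ behaves cohomologically like a closed $3$-orbifold. The Shimura curve is a surface in it. Each place above $\ell$ fills in this surface by a handlebody, whose core is the graph of supersingular $\ell$-isogenies. Two such handlebodies are glued by $\sigma$.

\subsection{The connecting map}

For $p \ge 5$ the admissible $\sigma$ can be described exactly. The Jacobian of the curve, at a tame level, gives finitely many two-dimensional mod $p$ representations of $\GalQ$. Each has a line singled out by $\lambda$. The square is a pullback if and only if $\sigma$ moves all of these lines (Theorems~\ref{thm:large} and~\ref{thm:main}).

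\begin{thm*}[Theorem~\ref{thm:dual}]
Let $p \ge 5$, and suppose that (\ref{eq:square}) is a pullback. Then the cofiber of $Q_{\lambda'} \to E_2^{h\Delta}$ is $\Sigma D_{K(2)}Q(\ell)$, and (\ref{eq:conj}) is a cofiber sequence with connecting map
$$ Q_\lambda \to E_2^{h\Delta} \to \Sigma D_{K(2)}Q(\ell). $$
\end{thm*}

At each of the primes $2$ and $3$ we treat just one value of $\ell$, and prove only the pullback statement. The argument of Section~\ref{sec:choice} uses the simplicity of $PSL_2$ in characteristic at least $5$. We make no claim for other $\ell$ at these two primes.

\begin{rmk}
Several of our ingredients have precedents.
\begin{itemize}
\item Behrens \cite{Modular} already read (\ref{eq:conj}) as a Lagrangian decomposition.
\item Boston and Ellenberg \cite{BE}, and Calegari and Dunfield \cite{CD}, recognize $p$-adic analytic completions of $3$-manifold groups from a computation at one finite level. Lemma~\ref{lem:Heegaard} is a profinite criterion of the same kind.
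\item Sections~\ref{sec:count} and~\ref{sec:Eis} are modeled on Mazur's study of the Eisenstein ideal and the Shimura subgroup \cite{Mazur}. We also use Ribet's change of lattice \cite{Ribet} and the matrix coefficient calculus of Wiles \cite{Wiles}.
\item Shimura curves enter homotopy theory in a different way in \cite{HL}, where they carry sheaves of ring spectra. We use only the fundamental group of the curve in characteristic zero.
\end{itemize}
\end{rmk}

\subsection{Organization of the paper}

Section~\ref{sec:curve} introduces the curve and a transversality condition on pairs of places. Section~\ref{sec:large} produces transverse pairs for $p \ge 5$, and Section~\ref{sec:six} does so for $p\ell = 6$. Section~\ref{sec:sphere} shows that transverse pairs give pullback squares, and identifies the connecting map. Throughout, we assume that $p \ge 5$ or $p\ell = 6$.

\section{The Shimura curve}\label{sec:curve}

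\subsection{The group $G$}

Let $G = D_p^\times/\QQ_p^\times$. It is the quotient of $\GG_2$ by the central subgroup $Z = \ZZ_p^\times \times p^{\widehat{\ZZ}}$. Both $\Gamma$ and $\Delta$ meet $Z$ in the dense subgroup $\pm \ell^\ZZ p^\ZZ$. Write $\br{\Gamma}$ and $\br{\Delta}$ for their images in $G$, and $\td{G}$ for the closure of $\br{\Gamma}$. Then $\td{G} = G$ for odd $p$. For $p = 2$, the group $\td{G}$ consists of the classes whose reduced norm is $1$, $2$, $3$, or $6$ modulo squares.

Let $P_i$ be the group of elements of norm one in $1 + \pi^i\calO_p$. We have $[P_i,P_j] \subset P_{i+j}$. The quotient $P_i/P_{i+1}$ has order $p^2$ for odd $i$, and order $p$ for even $i$.

Put $r = 1$, $2$, or $3$ according as $p \ge 5$, $p = 3$, or $p = 2$. Let $U \subset G$ be the image of $1 + \pi^r\calO_p$. Taking norms shows that
$$ U\td{G} = G, \qquad P := U \cap \td{G} \cong P_r. $$
The group $P$ is a torsion-free analytic pro-$p$ group with simple Lie algebra. It is therefore an orientable Poincar\'e duality group of dimension $3$ \cite{Lazard}, and its abelianization $P^{ab}$ is finite.

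For $p \ge 5$ the quotient $G/P$ is dihedral of order $2(p+1)$. It acts absolutely irreducibly on the $\FF_p$-vector space $P_1/P_2 \cong \FF_{p^2}$.

If $\calG$ is a group mapping onto $\td{G}$, we write $\calG_P$ for the preimage of $P$.

\subsection{Two uniformizations}

For an open subgroup $V \subset G$, let $X_V$ be the Shimura curve over $\QQ$ for the adjoint group of $B^\times$ with the following level: $V$ at $p$, all of $B_\ell^\times/\QQ_\ell^\times$ at $\ell$, and $PGL_2(\ZZ_q)$ at every other prime $q$. These curves have good reduction away from $p\ell$, and $G$ acts on the tower over $\QQ$. By strong approximation,
\begin{equation}\label{eq:complex}
X_V(\mathbb{C}) = \br{\Delta} \backslash (\mathcal{H} \times G/V),
\end{equation}
where $\mathcal{H}$ is the upper half plane.

The group $\br{\Gamma}$ is a cocompact lattice in $PGL_2(\QQ_\ell)$. It acts on the Bruhat--Tits tree $\mathcal{J}$ and on Drinfeld's half plane $\Omega$.

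\begin{thm}[\v{C}erednik--Drinfeld; see \cite{BC}, \cite{Varshavsky}]\label{thm:CD}
There is a $G$-equivariant isomorphism of towers of rigid analytic curves over $\QQ_\ell$
$$ X_V^{an} \cong \br{\Gamma} \backslash (\Omega \times G/V). $$
\end{thm}

The unramified twist in the usual statement is absent because we have divided by the Atkin--Lehner involution at $\ell$. The adelic double cosets have again been simplified by strong approximation.

Put $X = X_U$. The group $\br{\Gamma}_P = \br{\Gamma} \cap U$ is torsion-free, so it acts freely on $\mathcal{J}$ and is free of some rank $g \ge 2$. Thus $X^{an} = \br{\Gamma}_P \backslash \Omega$ is a Mumford curve. It is geometrically connected, of genus $g$ \cite{Mumford}.

Let $\Pi$ be the \'etale fundamental group of the orbifold $[X_{\br{\QQ}}/(G/U)]$. The tower gives a homomorphism $\Pi \to G$. By (\ref{eq:complex}), this is the profinite completion of $\br{\Delta}$ with its natural map to $G$, up to conjugation in $G$.

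Now let $\lambda : \br{\QQ} \to \br{\QQ}_\ell$ be an embedding. The quotients of $\Omega$ by the finite index subgroups of $\br{\Gamma}_P$ are geometrically connected finite \'etale covers of $X_{\QQ_\ell}$. Through $\lambda$ they give covers of $X_{\br{\QQ}}$. These covers determine a quotient $\Gamma_\lambda$ of $\Pi$, isomorphic to the profinite completion of $\br{\Gamma}$. By Theorem~\ref{thm:CD} we obtain surjections
$$ \Pi \to \Gamma_\lambda \to \td{G}. $$
The second of these restricts on $\br{\Gamma}$ to the inclusion, again up to conjugation in $G$. The group $\Pi_P$ is $\pi_1(X_{\br{\QQ}})$, and $\Gamma_{\lambda,P}$ is free profinite of rank $g$.

\subsection{The Tate module}

Let $L = \Pi_P^{ab} \otimes \ZZ_p$ be the $p$-adic Tate module of the Jacobian of $X$. It has commuting actions of $\GalQ$ and $G/U$. Define $N_\lambda$ by the $G/U$-equivariant exact sequence
$$ 0 \to N_\lambda \to L \to M \to 0, \qquad M = \Gamma_{\lambda,P}^{ab} \otimes \ZZ_p = H_1(\br{\Gamma}_P \backslash \mathcal{J}; \ZZ_p). $$
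By transport of structure, $N_{\lambda\sigma^{-1}} = \sigma N_\lambda$.

\begin{lem}\label{lem:Lagrangian}
The summand $N_\lambda$ is Lagrangian for the Weil pairing, so $N_\lambda \cong M^*(1)$. The decomposition group of $\lambda$ acts trivially on $M$, and by the cyclotomic character on $N_\lambda$.
\end{lem}

\begin{proof}
The summand $H^1(\Gamma_{\lambda,P};\ZZ_p)$ of $H^1(\Pi_P;\ZZ_p)$ has half the rank. It is isotropic because a free profinite group has no $H^2$. This proves the first assertion. The covers defining $\Gamma_\lambda$ are defined over $\QQ_\ell$ together with their automorphisms, which gives the second.
\end{proof}

The surjection $L \to P^{ab}$ kills every $N_\lambda$.

\begin{defn}
The embeddings $\lambda$ and $\lambda'$ are \emph{transverse} if the surjection
$$ L/(N_\lambda + N_{\lambda'}) \to P^{ab} $$
is an isomorphism.
\end{defn}

In the next two sections we fix $\lambda$ and write $N = N_\lambda$. For $\sigma \in \GalQ$, let
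$$ c_\sigma : N \to L \xrightarrow{\sigma} L \to M. $$
Then $\lambda$ and $\lambda\sigma^{-1}$ are transverse exactly when $\coker c_\sigma$ has the same order as $P^{ab}$. This is an open condition on $\sigma$.

We shall repeatedly use the following consequence of the Kronecker--Weber theorem and the choice of $\ell$.

\begin{lem}\label{lem:KW}
An abelian extension of $\QQ$, unramified at the primes other than $p$ and split completely at $\ell$, is trivial if $p$ is odd. If $(p,\ell) = (2,3)$, it is contained in $\QQ(\sqrt{-2})$.
\end{lem}

\section{Transverse places for $p \ge 5$}\label{sec:large}

In this section $p \ge 5$, so that $\ell \not\equiv \pm 1 \pmod p$. The letter $q$ denotes a prime not dividing $p\ell$, and $\omega$ is the mod $p$ cyclotomic character.

\subsection{The Hecke algebra}

Let $\TT \subset \End(L)$ be the $\ZZ_p$-algebra generated by the Hecke operators $T_q$. The Eichler--Shimura relation and the Jacquet--Langlands correspondence give
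\begin{equation}\label{eq:JL}
L \otimes \br{\QQ}_p \cong \bigoplus_f \rho_f \otimes \tau_f
\end{equation}
(see \cite{Carayol}). The sum is over the weight two newforms $f$ with trivial character and coefficients in $\br{\QQ}_p$ which are unramified away from $p\ell$, are Steinberg at $\ell$, and correspond at $p$ to an irreducible representation $\tau_f$ of $G/P$. The Galois representation $\rho_f$ is two-dimensional with cyclotomic determinant. On the summand of $f$, the operator $T_q$ acts by the trace of $\rho_f(\mathrm{Frob}_q)$.

In particular $\TT$ is reduced. By Chebotarev's theorem, the traces of the $\rho_f$ assemble to a function $t : \GalQ \to \TT$, which we extend linearly to the group ring.

Let $F$ be a Frobenius element in the decomposition group of $\lambda$. By Lemma~\ref{lem:Lagrangian}, the element $e = (F-1)/(\ell-1)$ projects $L$ onto $N$. It has rank one in each $\rho_f$. In the resulting decomposition $L = N \oplus M$, write
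$$ \sigma = \begin{pmatrix} a_\sigma & b_\sigma \\ c_\sigma & d_\sigma \end{pmatrix}, \qquad F = \begin{pmatrix} \ell & 0 \\ 0 & 1 \end{pmatrix}. $$
We study $c_\sigma$ one maximal ideal of $\TT$ at a time. Put $\ee = (p,\, T_q - 1 - q)$.

\begin{lem}\label{lem:nonEis}
Let $\mm \ne \ee$ be a maximal ideal of $\TT$. There is an absolutely irreducible representation $\br{\rho}_\mm : \GalQ \to GL_2(\TT/\mm)$ with the following properties. It is unramified away from $p\ell$, is unipotent on inertia at $\ell$, and sends $F$ to $\mathrm{diag}(\ell,1)$. The map $c_\sigma$ is surjective at $\mm$ if and only if $\br{\rho}_\mm(\sigma)$ moves the first coordinate line.
\end{lem}

\begin{proof}
Checking in each $\rho_f$ shows that $a_\sigma$ and $d_\sigma$ are multiplication by $t(e\sigma)$ and $t((1-e)\sigma)$. In the same way, $b_\sigma c_\tau$ and $c_\tau b_\sigma$ are both multiplication by
$$ x(\sigma,\tau) = t(e\sigma(1-e)\tau) \in \TT. $$
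Suppose that every $x(\sigma,\tau)$ lies in $\mm$. Then $a$ and $d$ are characters modulo $\mm$, with product $\omega$. The character $d$ is trivial on the decomposition group of $\lambda$, so it is trivial by Lemma~\ref{lem:KW}. This gives $\mm = \ee$, contrary to hypothesis.

So some $x(\sigma_1,\tau_1)$ is a unit at $\mm$. Then $c_{\tau_1} : N_\mm \to M_\mm$ is an isomorphism, which we use to identify these modules. Now $b_\sigma = x(\sigma,\tau_1)$ and $c_\sigma = x(\sigma_1,\sigma)/x(\sigma_1,\tau_1)$. All four matrix entries therefore lie in $\TT_\mm$, and we let $\br{\rho}_\mm$ be their reduction. Neither eigenline of $F$ is stable, so $\br{\rho}_\mm$ is absolutely irreducible. The remaining claims follow from the construction and Lemma~\ref{lem:Lagrangian}.
\end{proof}

\subsection{Eisenstein congruences}\label{sec:count}

Call a system of eigenvalues in $\br{\FF}_p$ \emph{exceptional} if it has the form $T_q \mapsto q^j(1+q)$. There are $p-1$ such systems. Let $\calM_k \supset \calS_k$ be the modular forms and cusp forms of weight $k$ for $\Gamma_0(\ell)$ over $\br{\FF}_p$.

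\begin{lem}\label{lem:cusp}
No exceptional system occurs in $\calS_k$ for even $k$ with $2 \le k \le p+1$.
\end{lem}

\begin{proof}
Such a system would lift to a newform $h$ of weight $k$ and level $1$ or $\ell$. Its semisimplified residual representation would be $\omega^j \oplus \omega^{j+1}$.

In this range of weights, the theorems of Fontaine and Deligne \cite[Theorems~2.5 and~2.6]{Edixhoven} describe the restriction to a decomposition group at $p$. It is irreducible if $a_p(h) \equiv 0$. Otherwise it has an unramified constituent on which Frobenius acts by $a_p(h)$. It follows that $a_p(h) \equiv 1$, that the residual representation is $1 \oplus \omega^{k-1}$, and that $k \equiv 2$ or $0 \pmod{p-1}$.

If $h$ has level $\ell$, then $\{a_\ell(h), \ell a_\ell(h)\} \equiv \{1, \ell^{k-1}\}$. Hence $a_\ell(h) \equiv 1$ when $k \equiv 2$, and $a_\ell(h) \equiv \ell^{k-1}$ when $k \equiv 0$. If $h$ has level $1$, we replace it by the $\ell$-stabilization satisfying the same congruence. Let $G_k$ be the normalized Eisenstein series, with constant term $-B_k/2k$.

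Suppose that $k \equiv 2$. The form $G_k(z) - \ell^{k-1}G_k(\ell z) - h$ then has Fourier expansion congruent to the nonzero constant $(\ell-1)/24$. A mod $p$ form with such an expansion has weight divisible by $p-1$ \cite[\S 4.4]{Katz}. This is impossible because $p \ge 5$.

Suppose that $k = p-1$. Then $G_k(z) - G_k(\ell z)$ and $h$ have congruent Fourier expansions, so they agree modulo $p$. At the cusp $0$, the constant term of the first form is a unit multiple of $(\ell^{p-1}-1)B_{p-1}$. This is a $p$-adic unit, by the von Staudt--Clausen theorem and because $\ell^{p-1} \not\equiv 1 \pmod{p^2}$. Since $h$ is cuspidal, we again have a contradiction.
\end{proof}

Let $\calW$ be the space of $\br{\FF}_p$-valued functions on $D^\times \backslash (D \otimes \mathbb{A}_f)^\times / K$. Here the level $K$ is $1 + \pi\calO_p$ at $p$, Iwahori at $\ell$, and maximal elsewhere. Let $A \in \calM_{p-1}$ be the Hasse invariant.

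\begin{thm}[Serre \cite{Serre}; see also {\cite[\S 7]{Edixhoven}}]\label{thm:Serre}
There is a decomposition $\calW = \bigoplus_{k \bmod p^2-1} \calW_k$, where $\calW_k$ is the space of weight $k$ forms on the supersingular locus. The Hecke module $\calW_{k+p+1}$ is $\calW_k$ with $T_q$ multiplied by $q$. There are exact sequences
$$ 0 \to \calM_k/A\calM_{k-p+1} \to \calW_k \to \calS_{p+1-k}^*, $$
whose maps commute with $T_q$ up to fixed powers of $q$.
\end{thm}

Our level is obtained from full level $\ell^2$ by taking invariants under a group of order prime to $p$.

\begin{prop}\label{prop:count}
The sum of $\dim \tau_f$, over the forms $f$ in (\ref{eq:JL}) with $a_q(f) \equiv 1+q$ for all $q$, is at most $2$.
\end{prop}

\begin{proof}
Each such $f$ transfers to $D^\times$ and contributes $\dim\tau_f$ to the generalized eigenspace of $\calW$ for $T_q \mapsto 1+q$. The constant functions contribute one more dimension. So it suffices to bound the dimension of this generalized eigenspace by $3$.

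By Theorem~\ref{thm:Serre}, that dimension is the total multiplicity of all exceptional systems in $\calW_0 \oplus \dots \oplus \calW_p$. The odd weights vanish. By Lemma~\ref{lem:cusp}, the even weights contribute only through $\calM_k/\calS_k$.

This quotient has dimension at most $2$, and $T_q$ acts on it by $1 + q^{k-1}$. That system is exceptional only for $k = 0$, $2$, and $p-1$. Weight $0$ contributes one dimension. Weight $2$ contributes at most one, by the residue theorem. Weight $p-1$ contributes at most one, because the noncuspidal form $A$ maps to zero in $\calW_{p-1}$.
\end{proof}

\subsection{The Eisenstein component}\label{sec:Eis}

\begin{prop}\label{prop:Eis}
The ideal $\ee$ is maximal. There is a nonsplit representation
$$ \br{\rho}_\ee = \begin{pmatrix} \omega & 0 \\ * & 1 \end{pmatrix} : \GalQ \to GL_2(\FF_p), \qquad \br{\rho}_\ee(F) = \mathrm{diag}(\ell,1), $$
such that $(\coker c_\sigma)_\ee$ has order at least $p^2$, with equality if and only if $\br{\rho}_\ee(\sigma)$ moves the first coordinate line.
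\end{prop}

\begin{proof}
The group $\GalQ$ acts trivially on the quotient $P_1/P_2$ of $L$, because $G$ acts on the tower over $\QQ$. Since $T_q = \mathrm{Frob}_q + q\,\mathrm{Frob}_q^{-1}$, this quotient is killed by $\ee$. So $\ee$ is maximal, and $P_1/P_2$ is a quotient of $L_\ee$.

The order of $G/P$ is prime to $p$. Hence $P_1/P_2$ lifts to a representation $\tau$ of rank two over $\ZZ_p$, which occurs in $L_\ee$. By Proposition~\ref{prop:count}, exactly one form $f$ contributes to $L_\ee$. Therefore $L_\ee = \tau \otimes L_0$, where $L_0$ is a $\ZZ_p$-lattice of rank two realizing $\rho_f$.

Choose a basis $e_1, e_2$ of $L_0$ in which $F = \mathrm{diag}(\ell,1)$, and regard $a_\sigma, b_\sigma, c_\sigma, d_\sigma$ as elements of $\ZZ_p$. The cokernel in question is $(\ZZ_p/c_\sigma)^2$. It surjects onto $P_1/P_2$, so $p$ divides every $c_\sigma$. Thus $a$ and $d$ are characters modulo $p$. As in Lemma~\ref{lem:nonEis}, they are $\omega$ and $1$.

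The lattice $L_1 = \langle e_1, pe_2 \rangle$ is stable, and $\sigma$ acts on it by
$$ \begin{pmatrix} a_\sigma & pb_\sigma \\ c_\sigma/p & d_\sigma \end{pmatrix}. $$
Let $\br{\rho}_\ee = L_1/pL_1$. It remains to show that this is not $\omega \oplus 1$.

Since $\tau_f$ is two-dimensional and trivial on $P$, the form $f$ is supercuspidal of depth zero at $p$. Its Weil--Deligne representation at $p$ is irreducible, and inertia acts by tame characters $\theta \oplus \theta^p$. The central character is trivial, so $\theta^{p+1} = 1$. By local-global compatibility at $p$ \cite{Saito}, the restriction of $\rho_f$ to $\mathrm{Gal}(\br{\QQ}_p/\QQ_p)$ is irreducible. Moreover it becomes crystalline, with Hodge--Tate weights $0$ and $1$, over the Galois extension
$$ K_1 = \QQ_{p^2}(p^{1/(p+1)}). $$
By \cite{Breuil}, the lattice $L_1$ is then the Tate module of a $p$-divisible group over $\calO_{K_1}$, of height two and dimension one. This group is connected, since otherwise its identity component would give a line stable under $\mathrm{Gal}(\br{\QQ}_p/\QQ_p)$. So it is a formal group of height two.

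Normalize the valuation by $v(p) = 1$. By Weierstrass preparation applied to the $p$-series, the $p^2-1$ nonzero $p$-torsion points have positive valuations with sum $1$. If $L_1/pL_1 = \omega \oplus 1$, these points are all rational over $K_1(\mu_p)$. That field has ramification index $\mathrm{lcm}(p+1,p-1) = (p^2-1)/2$. The sum of the valuations is then at least $2$, a contradiction.
\end{proof}

\subsection{The choice of $\sigma$}\label{sec:choice}

Each $\br{\rho}_\mm$ excludes a proper subgroup of $\GalQ$. A group can be a finite union of proper subgroups, so we need to know the images of these representations.

\begin{lem}\label{lem:Dickson}
For $\mm \ne \ee$, the projective image of $\br{\rho}_\mm$ is conjugate to $PSL_2(k)$ or $PGL_2(k)$, for a finite field $k$ of characteristic $p$.
\end{lem}

\begin{proof}
By Dickson's classification, the only alternative is that the image has order prime to $p$ and is dihedral, $A_4$, $S_4$, or $A_5$. In that case it is unramified at $\ell$, since inertia is unipotent.

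The image of $F$ has even order $p-1 \ge 4$. This excludes $A_4$ and $A_5$. In a dihedral group $F$ would be a rotation. Then $\ell$ would split in a quadratic field unramified away from $p$, contradicting Lemma~\ref{lem:KW}.

For $S_4$ we would have $p = 5$. The quotient $S_3$ would give a cyclic cubic extension of $\QQ(\sqrt{5})$ unramified away from $\sqrt{5}$. There is none, since this field has class number one and the residue field is $\FF_5$.
\end{proof}

\begin{thm}\label{thm:large}
Let $p \ge 5$. The embeddings $\lambda$ and $\lambda\sigma^{-1}$ are transverse if and only if $\br{\rho}_\mm(\sigma)$ moves the first coordinate line for every maximal ideal $\mm$ of $\TT$. Such elements $\sigma$ exist.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:nonEis} and Proposition~\ref{prop:Eis}, the condition says that $\coker c_\sigma$ has order $p^2$. This cokernel always surjects onto $P^{ab}$, which surjects onto $P_1/P_2$. So the existence of one such $\sigma$ shows that $P^{ab}$ has order $p^2$, and proves the equivalence as well.

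Let $H$ be the image of $\GalQ$ in the product of the projective images of all the $\br{\rho}_\mm$. Let $H^\infty$ be the last term of its derived series. It projects trivially to the solvable factor indexed by $\ee$. By Lemma~\ref{lem:Dickson}, it projects onto a simple group $PSL_2(k)$ in each other factor.

By Goursat's lemma, $H^\infty = H_1 \times \dots \times H_n$ with each $H_i$ simple. For each $\mm \ne \ee$, the projection is an isomorphism on one $H_i$ and is trivial on the others. Each $H_i$ is normal in $H$, being the centralizer in $H^\infty$ of the kernel of such a projection.

The stabilizer in $H_i$ of the line of $\br{\rho}_\mm$ is a Borel subgroup $B_\mm$, that is, a Sylow $p$-normalizer. An element of $H$ fixes this line exactly when it normalizes $B_\mm$. Since $F$ has two eigenlines, it normalizes at most two Borel subgroups of $H_i$. So at most two subgroups of a given $H_i$ occur as $B_\mm$, however many $\mm$ are attached to it.

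Choose $\sigma_0 \in H$ moving the line of $\br{\rho}_\ee$, and consider $\sigma = \sigma_0 h_1 \cdots h_n$ with $h_i \in H_i$. Any such $\sigma$ still moves that line. To move the other lines, each $h_i$ must avoid at most two cosets of subgroups of index at least $p+1$. This is always possible.
\end{proof}

\section{The curve of discriminant $6$}\label{sec:six}

In this section $p\ell = 6$. We compute the isogeny graph directly.

\subsection{The graph}

There is one supersingular curve in characteristic $p$, and $\calO^\times$ surjects onto $SL_2(\FF_\ell)$. So $\br{\Gamma}$ is transitive on the oriented edges of $\mathcal{J}$. A vertex stabilizer has order $24$ for $p = 2$, and order $12$ for $p = 3$. The group $G/U = \br{\Gamma}/\br{\Gamma}_P$ has order $48$ or $72$, respectively. It acts faithfully on the connected graph $\br{\Gamma}_P \backslash \mathcal{J}$, and transitively on its oriented edges.

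For $p = 2$ the graph has two vertices of valence four, so it consists of four parallel edges. For $p = 3$ it has six vertices of valence three, so it is the complete bipartite graph $K_{3,3}$. In both cases $G/U$ is the full automorphism group.

Thus $M$ is the $p$-adic completion of the root lattice $A_3$, or of $A_2 \otimes A_2$. These lattices span absolutely irreducible rational representations of $G/U$. It follows that the Jacobian of $X$ is isogenous to a power of an elliptic curve $J$ over $\QQ$, with good reduction away from $6$.

The standard inner product embeds $M$ in $M^* \cong N$. The elementary divisors are $(1,1,4)$ for $p = 2$, and $(1,3,3,9)$ for $p = 3$. By Schur's lemma, $c_\sigma : M^* \to M$ is multiplication by a scalar. If this scalar has valuation $j$, then
\begin{equation}\label{eq:coker}
\coker c_\sigma \cong
\begin{cases}
(\ZZ/2^j)^2 \oplus \ZZ/2^{j-2}, & p = 2, \\
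\ZZ/3^j \oplus (\ZZ/3^{j-1})^2 \oplus \ZZ/3^{j-2}, & p = 3.
\end{cases}
\end{equation}

\begin{lem}\label{lem:Pab}
The order of $P^{ab}$ is at least $2^7$ for $p = 2$, and at least $3^4$ for $p = 3$.
\end{lem}

\begin{proof}
For $p = 3$, the group $P_2/P_5$ has order $3^4$. Its subgroup $P_3/P_5$ is central with cyclic quotient, so it is abelian.

For $p = 2$, the group $P_3/P_8$ has order $2^8$. Every element of $P_4$ is a scalar multiple of an element of $1 + \pi^5\calO_2$. So $P_4/P_8$ is central, with quotient $(\ZZ/2)^2$. The commutator subgroup of $P_3/P_8$ therefore has order at most $2$.
\end{proof}

\subsection{Transversality}

\begin{thm}\label{thm:six}
If $p\ell = 6$, then $\lambda$ and $\lambda\sigma^{-1}$ are transverse for some $\sigma$.
\end{thm}

\begin{proof}
By (\ref{eq:coker}) and Lemma~\ref{lem:Pab}, we always have $j \ge 3$ for $p = 2$, and $j \ge 2$ for $p = 3$. Equality gives transversality. Suppose that equality never holds. Then the Galois module
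$$ Y = L \Big/ \sum_{\sigma} \sigma N $$
is either $M$, or has the form (\ref{eq:coker}) with $j \ge 4$ for $p = 2$ and $j \ge 3$ for $p = 3$.

The field cut out by $Y$ is unramified away from $p$ and split completely at $\ell$, by Lemma~\ref{lem:Lagrangian}. Its Galois group $H$ is a subquotient of $GL_2(\ZZ_p)$, and so is prosolvable. Let $\phi$ be a Frobenius element at $5$. The Hasse bound for $J$ gives
$$ \phi^2 - a\phi + 5 = 0 \ \text{ on } L, \qquad a \in \ZZ, \quad |a| \le 4. $$

For $p = 3$, Lemma~\ref{lem:KW} shows that $H$ is trivial. So $6 - a$ kills $Y$. This is impossible, since $27$ does not divide $6-a$.

For $p = 2$, the maximal abelian subextension lies in $\QQ(\sqrt{-2})$. That field has class number one and residue field $\FF_2$ at its prime above $2$. Its abelian extensions unramified away from $2$ are therefore pro-$2$. So the maximal metabelian quotient of $H$ is a pro-$2$ group whose abelianization has order at most $2$. It follows that $H$ has order at most $2$.

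Hence $\phi^2 = 1$ and $a\phi = 6$ on $Y$, so that $36 - a^2$ kills $Y$. Thus $Y$ is finite and $16$ divides $36-a^2$, which forces $a = \pm 2$. Then $\phi = \pm 3 + \nu$ with $2\nu = 0$. Since $Y[2] \subset 2Y$, we have $\nu^2 = 0$. Therefore $1 = \phi^2 = 9$ on $Y$, contradicting $8Y \ne 0$.
\end{proof}

\section{Relation to the $K(2)$-local sphere}\label{sec:sphere}

\subsection{Homotopy fixed points}

The spectrum $E_2$ is the $K(2)$-localization of a discrete $\GG_2$-equivariant $E_\infty$-ring $F_2$, the colimit of its homotopy fixed points under open subgroups \cite{DH}, \cite{BD}. For a profinite group $\calG$ mapping onto $\td{G}$, put $\calG^\sharp = \calG \times_G \GG_2$. This is a central extension of $\calG$ by $Z$. Using continuous cochains, define
$$ E(\calG) = \Tot\, L_{K(2)} \Map^c\bigl((\calG^\sharp)^\bullet, F_2\bigr). $$
This is a contravariant functor to $K(2)$-local $E_\infty$-rings, and $E(\td{G}) = \td{S}$. We set $Q_\lambda = E(\Gamma_\lambda)$.

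For a finite complex $W$ of type $2$, the groups $(E_2)_tW$ are discrete $p$-primary $\GG_2$-modules. There is a spectral sequence
\begin{equation}\label{eq:ss}
H^s_c(\calG^\sharp; (E_2)_tW) \Rightarrow \pi_{t-s}(E(\calG) \wedge W).
\end{equation}
Smashing with $W$ detects equivalences of $K(2)$-local spectra. A cosimplicial spectrum whose spectral sequence has vanishing $E_2$-term has contractible totalization. So equivalences and pullbacks may be checked on these cochain complexes.

\begin{lem}\label{lem:discrete}
There are equivalences of $E_\infty$-rings $Q_\lambda \simeq E_2^{h\Gamma} \simeq Q(\ell)_{K(2)}$ and $E(\Pi) \simeq E_2^{h\Delta}$.
\end{lem}

\begin{proof}
After acting by an element of $\GG_2$, we may assume that the composite $\br{\Gamma} \to \Gamma_\lambda \to G$ is the inclusion. We then have a map of central extensions $\Gamma \to \Gamma_\lambda^\sharp$. Restriction of cochains gives $Q_\lambda \to E_2^{h\Gamma}$.

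Finitely generated abelian groups, finitely generated virtually free groups, and cocompact Fuchsian groups are good in the sense of Serre and of type $FP_\infty$. With discrete torsion coefficients, each therefore has the same cohomology as its profinite completion. This applies to $\br{\Gamma}$, to $\br{\Delta}$, and to $\pm\ell^\ZZ p^\ZZ$. The profinite completion of the last group surjects onto $Z$, with kernel of order prime to $p$.

The Hochschild--Serre spectral sequence now shows that $\Gamma \to \Gamma_\lambda^\sharp$ is an isomorphism on cohomology with discrete $p$-primary coefficients. So $Q_\lambda \simeq E_2^{h\Gamma}$, and Theorem~\ref{thm:Behrens} applies. The proof for $\Delta$ is the same.
\end{proof}

The square (\ref{eq:square}) is obtained by applying $E(-)$ to the two factorizations of $\Pi \to \td{G}$, through $\Gamma_\lambda$ and through $\Gamma_{\lambda'}$. At $p = 2$ the element of $\GG_2$ used above need not lie in $\td{\GG}_2$. So we do not assert that $Q_\lambda \simeq Q(\ell)_{K(2)}$ is an equivalence of $\td{S}$-algebras at that prime.

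\subsection{The pullback square}

Let $\calC$ be the homotopy pullback of the continuous $\ZZ_p$-valued cochain complexes
$$ C^*(\Gamma_{\lambda,P}) \to C^*(\Pi_P) \leftarrow C^*(\Gamma_{\lambda',P}), $$
and let $\psi : C^*(P) \to \calC$ be the natural map.

\begin{lem}\label{lem:Heegaard}
The map $\psi$ is an isomorphism on mod $p$ cohomology if and only if $\lambda$ and $\lambda'$ are transverse.
\end{lem}

\begin{proof}
The Mayer--Vietoris sequence gives $H^0(\calC) = \ZZ_p$, and
$$ H^1(\calC; R) = \Hom\bigl(L/(N_\lambda + N_{\lambda'}), R\bigr) $$
for $R = \ZZ_p$ or $\QQ_p/\ZZ_p$. Its boundary map $\partial$ gives an isomorphism $\ZZ_p \cong H^2(\Pi_P) \to H^3(\calC)$, and the higher groups vanish. A mod $p$ isomorphism is also one with coefficients in $\QQ_p/\ZZ_p$, so it implies transversality.

Conversely, suppose that the pair is transverse. Then $H^1(\calC) = 0$. Counting ranks shows that $H^2(\calC)$ is finite, so that
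$$ H^2(\calC) \cong H^1(\calC;\QQ_p/\ZZ_p) = \Hom(P^{ab},\QQ_p/\ZZ_p). $$
By Poincar\'e duality, the integral cohomology groups of $P$ are likewise
$$ \ZZ_p, \quad 0, \quad \Hom(P^{ab},\QQ_p/\ZZ_p), \quad \ZZ_p. $$
Thus $\psi$ is an integral isomorphism in degrees at most $2$. Since both groups in degree $3$ are torsion-free, it is also a mod $p$ isomorphism in degrees at most $2$.

Choose a nonzero class $x \in H^1(P;\FF_p)$. It remains nonzero on $\Pi_P$, so there is a class $y \in H^1(\Pi_P;\FF_p)$ with $xy \ne 0$. Write $\partial y = \psi(z)$ with $z \in H^2(P;\FF_p)$. The map $\partial$ is linear over $H^*(P;\FF_p)$ up to sign, so
$$ \psi(xz) = \pm\partial(xy) \ne 0. $$
Hence $\psi$ is an isomorphism in degree $3$ as well.
\end{proof}

For $p \ge 5$ we can make (\ref{eq:ss}) explicit. Take $W$ to be the Smith--Toda complex $V(1)$, so that $(E_2)_*W = \br{\FF}_p[u^{\pm 1}]$. In this case $\pi^2 = -p$. The open normal subgroup
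$$ P_1 \times (1 + p\ZZ_p) \times \pi^{2\widehat{\ZZ}} \subset \GG_2 $$
has quotient $\Phi = \FF_{p^2}^\times \rtimes C_2$, of order prime to $p$. Its first two factors act trivially on $\br{\FF}_p[u^{\pm 1}]$. The third has invariants $\FF_{p^2}[u^{\pm 1}]$ and no higher cohomology. Therefore the $E_2$-term is
\begin{equation}\label{eq:V1}
\bigl( H^*(\calG_P;\FF_p) \otimes \Lambda[\zeta] \otimes \FF_{p^2}[u^{\pm 1}] \bigr)^\Phi,
\end{equation}
where $\zeta$ generates $H^1(1+p\ZZ_p;\FF_p)$.

The central subgroup $\FF_p^\times$ forces $t \equiv 0 \pmod{2p-2}$. For the groups in our square, and for the fibers and the total fiber of the square, the filtration $s$ is at most $5$. Since $2p-2 \ge 8$, there are no differentials or hidden extensions. So (\ref{eq:V1}) and its relative versions compute $V(1)$-homology, including products.

\begin{thm}\label{thm:main}
Suppose that $p \ge 5$ or $p\ell = 6$. The set of $\sigma \in \GalQ$ for which $\lambda$ and $\lambda' = \lambda\sigma^{-1}$ are transverse is open and nonempty. For these $\sigma$, the square (\ref{eq:square}) is a pullback of $E_\infty$-rings. If $p \ge 5$, it is a pullback for no other $\sigma$.
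\end{thm}

\begin{proof}
Openness was noted in Section~\ref{sec:curve}. The set is nonempty by Theorems~\ref{thm:large} and~\ref{thm:six}.

Take a transverse pair. By Lemma~\ref{lem:Heegaard}, the cochain complexes of $P$, $\Gamma_{\lambda,P}$, $\Gamma_{\lambda',P}$, and $\Pi_P$ form a homotopy pullback with coefficients in $\FF_p$. Every finite $p$-primary $P$-module has trivial composition factors. By induction on length and passage to filtered colimits, the same holds for all discrete $p$-primary $P$-modules.

Taking derived invariants under $\td{G}/P$ gives a homotopy pullback for $\td{G}$, $\Gamma_\lambda$, $\Gamma_{\lambda'}$, and $\Pi$. Its coefficients may be any discrete $p$-primary $\td{G}$-module, and hence any bounded below complex of such modules. Finally,
$$ R\Gamma(\calG^\sharp; (E_2)_tW) \simeq R\Gamma\bigl(\calG; R\Gamma(Z; (E_2)_tW)\bigr), $$
and the inner complex is a complex of $\td{G}$-modules which does not depend on $\calG$. So the cochain complexes of (\ref{eq:ss}) form a homotopy pullback. Therefore (\ref{eq:square}) is a pullback of spectra, and hence of $E_\infty$-rings.

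Now let $p \ge 5$ and take a pair which is not transverse. By Lemma~\ref{lem:Heegaard}, the fiber of $\psi$ has nonzero mod $p$ cohomology $K^*$. The total fiber of (\ref{eq:square}) has $V(1)$-homology
$$ \bigl(K^* \otimes \Lambda[\zeta] \otimes \FF_{p^2}[u^{\pm 1}]\bigr)^\Phi. $$
Every character of $\FF_{p^2}^\times$ occurs among the powers of $u$, so the invariants of this subgroup are nonzero. By Galois descent, so are the invariants of $\Phi$. The square is therefore not a pullback.
\end{proof}

\subsection{Duality}

Let $I$ be the fiber of $Q_{\lambda'} \to E_2^{h\Delta}$. It is a $Q_{\lambda'}$-module. When (\ref{eq:square}) is a pullback, $I$ is also the fiber of $\td{S} \to Q_\lambda$, and so has a map $\epsilon : I \to \td{S}$. For odd $p$, let
$$ \theta : I \to D_{K(2)}Q_{\lambda'} $$
be adjoint to the composite $Q_{\lambda'} \wedge I \to I \xrightarrow{\epsilon} S_{K(2)}$. By construction, $D\eta \circ \theta = \epsilon$.

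\begin{thm}\label{thm:dual}
Let $p \ge 5$, and let $\lambda$ and $\lambda'$ be transverse. Then $\theta$ is an equivalence. Consequently (\ref{eq:conj}) is a cofiber sequence, with connecting map
$$ Q_\lambda \to E_2^{h\Delta} \to \Sigma I \xrightarrow{\Sigma\theta} \Sigma D_{K(2)}Q_{\lambda'}. $$
\end{thm}

\begin{proof}
We first work with $\FF_p$-cohomology at level $P$. The relative groups $H^*(\Gamma_{\lambda',P},\Pi_P)$ are
$$ H^1(\Pi_P)/H^1(\Gamma_{\lambda',P}) \ \text{ in degree $2$}, \qquad H^2(\Pi_P) \ \text{ in degree $3$}, $$
and vanish in other degrees. The map corresponding to $\epsilon$ is
$$ H^*(\Gamma_{\lambda',P},\Pi_P) \cong H^*(P,\Gamma_{\lambda,P}) \to H^*(P). $$
It is an isomorphism in degree $3$, because $\Gamma_{\lambda,P}$ is free. In particular $G/P$ acts trivially on $H^3(P)$, since automorphisms of $X$ act trivially on $H^2(\Pi_P)$. By Lemma~\ref{lem:Lagrangian}, the subspace $H^1(\Gamma_{\lambda',P})$ of $H^1(\Pi_P)$ is Lagrangian. Hence the pairing
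\begin{equation}\label{eq:Lefschetz}
H^i(\Gamma_{\lambda',P}) \otimes H^{3-i}(\Gamma_{\lambda',P},\Pi_P) \to H^3(P)
\end{equation}
is perfect. The cup product pairing on $H^*(P)$ is also perfect.

Tensor these two pairings with the product pairing on $\Lambda[\zeta]$ and the trace pairing on $\FF_{p^2}[u^{\pm 1}]$. They remain perfect on $\Phi$-invariants, because $\Phi$ has order prime to $p$.

For $p \ge 5$ the complex $V(1)$ is a ring spectrum \cite{Oka}. Put $V = L_{K(2)}V(1)$. By (\ref{eq:V1}) we have $\pi_{-4}V \cong \FF_p$, and we obtain perfect pairings of finite groups
\begin{align}
\pi_iV \otimes \pi_{-4-i}V & \to \pi_{-4}V, \label{eq:pair1} \\
V_iI \otimes V_{-4-i}Q_{\lambda'} & \to V_{-4}I \xrightarrow{\epsilon} \pi_{-4}V. \label{eq:pair2}
\end{align}
Here $V_*$ agrees with $V(1)_*$ on $K(2)$-local spectra, because $V = L_{E(2)}V(1)$ and $E(2)$-localization is smashing.

For any spectrum $Y$, multiplication on $V$ gives a natural map
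$$ [\Sigma^iY, V] \to \Hom(V_{-4-i}Y, \pi_{-4}V). $$
Both sides are cohomology theories in $Y$, and the map is an isomorphism on spheres by (\ref{eq:pair1}). So it is always an isomorphism.

Take $Y = Q_{\lambda'}$. Since $V(1)$ is finite, the left side is $V(1)_i(D_{K(2)}Q_{\lambda'})$. Under this identification, $V(1)_i\theta$ is the adjoint of (\ref{eq:pair2}), and so is an isomorphism. Both the source and the target of $\theta$ are $K(2)$-local, so $\theta$ is an equivalence. The description of the connecting map follows from the pullback square.
\end{proof}

\end{document}
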